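# Degree-zero boundary data with no continuous harmonic extension into the two-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth star-shaped domains in $\mathbb R^3$, arbitrarily $C^{1,\alpha}$-close to the ball, and smooth degree-zero boundary maps into $S^2$ that have no continuous harmonic extension. On every smooth bounded non-convex domain we also find smooth data for which the Dirichlet energy has no minimizer among continuous maps, and every minimizer of the relaxed energy has a nontrivial minimal connection. No symmetry is imposed on the maps.

## 1. Introduction

A *domain* is a bounded connected open set $\Omega\subset\mathbb R^3$ with smooth boundary and outer normal $\nu$. Write $E(u,A)=\int_{A\cap\Omega}|\nabla u|^2$ and $E(u)=E(u,\Omega)$. For a smooth map $g:\partial\Omega\to S^2$ of degree zero, put
$$\mathcal C_g=\{u\in H^1(\Omega,S^2)\cap C^0(\overline\Omega):u|_{\partial\Omega}=g\},\qquad m(g)=\inf_{\mathcal C_g}E .$$
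Let $\overline{\mathcal C}_g$ be the strong $H^1$ closure of $\mathcal C_g$. Bethuel, Brezis and Coron [BBC] showed that the relaxed energy
$$\mathcal R_g(u)=\inf\{\liminf E(u_j):u_j\in\mathcal C_g,\ u_j\rightharpoonup u\}$$
equals $E(u)+8\pi L(u)$, where $L(u)$ is the length of a minimal connection of the singularities of $u$. Its minimum is $m(g)$.

The following questions have been open since the work of Hardt–Lin [HL] and [BBC].

1. Is there a harmonic map $\Omega\to S^2$, continuous on $\overline\Omega$, with boundary values $g$?
2. Is $m(g)$ attained in $\mathcal C_g$?
3. Are the minimizers of $\mathcal R_g$ continuous on $\overline\Omega$?
4. Do they satisfy $L(u)=0$?

The first question is usually attributed to Schoen. For the ball, see Section 4 of Brezis's problem list [Br]. For the regularity problem on general domains, see [GHY].

**Previous results.** Hardt and Lin [HL] found degree-zero data for which all $H^1$ minimizers are singular, and Mazowiecka and Strzelecki [MS] proved a density theorem for such data. This does not exclude other, smooth, solutions. Giaquinta, Modica and Souček [GMS] proved that relaxed minimizers are smooth in $\Omega$ outside a closed set of locally finite length. If $8\pi$ is replaced by a smaller coefficient, minimizers have finitely many singularities [BB].

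The negative results known to me all restrict the maps to an axially symmetric class. Symmetric relaxed minimizers can have isolated singularities (Hardt–Lin–Poon [HLP]) or a vertical part (Martinazzi [Ma]), and smooth *symmetric* harmonic extensions may fail to exist (Ding–Wang [DW]). The recent finiteness theorem of Dai–Wang–Wang [DWW] also concerns symmetric minimizers.

**New results.** For general domains, all four questions have negative answers.

**Theorem 1.** *Let $K$ be a convex domain whose boundary contains a flat disc. There are smooth embeddings $\Psi_\delta:\overline K\to\mathbb R^3$, converging smoothly to the identity as $\delta\downarrow0$, with the following property. For each small $\delta>0$, the domain $\Omega=\Psi_\delta(K)$ is strictly star-shaped, and there is a smooth $g:\partial\Omega\to S^2$ of degree zero for which*
$$-\Delta u=|\nabla u|^2u\ \text{ in }\Omega,\qquad u=g\ \text{ on }\partial\Omega \tag{1.1}$$
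*has no solution $u\in C^2(\Omega,S^2)\cap C^0(\overline\Omega)$. Every convex domain, in particular the ball, is a limit of such domains $\Omega$ in $C^{1,\alpha}$, for every $\alpha<1$.*

**Theorem 2.** *On every non-convex domain there is a smooth $g:\partial\Omega\to S^2$ of degree zero such that $E(u)>m(g)$ for all $u\in\overline{\mathcal C}_g$. In particular, $m(g)$ is not attained in $\mathcal C_g$, and every minimizer $u$ of $\mathcal R_g$ satisfies $L(u)>0$ and $u\notin C^0(\overline\Omega)$.*

Thus convexity is necessary for a positive answer to any of questions 2–4. The proofs need a concave boundary direction, so they do not settle the case of the round ball itself.

**Method.** The starting point is the device used by Hüsken [Hü] for Cosserat solids, which goes back to [HL] and [BCL]. One inserts thin dipoles of controlled energy across the boundary, takes their trace as boundary data, and analyses all solutions by slicing and degree. Here we place the two boundary charges so that the string joining them must run along a concave part of $\partial\Omega$.

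The main new step, Proposition 4.1, shows that the energy of smooth harmonic maps cannot concentrate on such a string. Its tension presses it against the boundary and forces its thickness to be exactly zero. We prove this by an improvement-of-flatness iteration in the spirit of De Giorgi. In Theorem 1, Pohozaev identities of the kind used in [KW] replace minimality.

## 2. Preliminaries

Fix $p=(0,0,1)\in S^2$. For a map $w$ from an oriented surface to $S^2$, let $J(w)$ be its Jacobian. We use four known results.

**(R1)** A weakly harmonic map $u:B_R\to S^2$ with $|u-p|\le\frac12$ is smooth, with $|\nabla u|\le C/R$ on $B_{R/2}$ [HKW, Ch]. Linear estimates for $\Delta u_i+|\nabla u|^2u_i=0$, $i=1,2$, then give $|\nabla u(0)|\le CR^{-1}\sup|u-p|$. The function $\operatorname{dist}_{S^2}(u,p)$ is subharmonic.

**(R2)** A stationary harmonic map $u:B_R\subset\mathbb R^3\to S^2$ with $R^{-1}\int_{B_R}|\nabla u|^2$ sufficiently small is smooth on $B_{R/4}$, with $|\nabla u|^2\le CR^{-3}\int_{B_R}|\nabla u|^2$ there [Ev, Sc].

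**(R3)** If $\Delta v+Vv=0$ in $B_{4R}$ and $|V|\le M$, then
$$\|v\|_{L^2(B_{2R})}\le C\|v\|_{L^2(B_R)}^{\alpha}\|v\|_{L^2(B_{4R})}^{1-\alpha},$$
where $C$ and $\alpha\in(0,1)$ depend only on $M$ and $R$ [ARRV].

**(R4)** If $S^2$-valued maps $w_n$ on a planar disc converge weakly in $H^1$ to a constant, then a subsequence of $J(w_n)$ converges weakly as measures in the open disc to a finite sum $4\pi\sum d_i\delta_{\xi_i}$, with $d_i\in\mathbb Z$ [BCL, Appendix E].

### Flux and dipole data

Define $D(u)$ by $D(u)\cdot(v\times w)=u\cdot(\partial_vu\times\partial_wu)$. Then $2|D(u)|\le|\nabla u|^2$. For $u\in\overline{\mathcal C}_g$, $\omega\in C^\infty(S^2)$ and Lipschitz $\zeta$,
$$\int_\Omega\omega(u)D(u)\cdot\nabla\zeta=\int_{\partial\Omega}\zeta\,\omega(g)J(g). \tag{2.1}$$
Indeed, extend $u\in\mathcal C_g$ to an outer collar, constantly along normals. Mollifying and projecting to $S^2$ shows that $\omega(u)D(u)$ is divergence free, and integration by parts in the collar gives (2.1). The identity passes to strong limits.

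Let $P_\pm$ be distinct points of $\partial\Omega$. We call smooth maps $g_n:\partial\Omega\to S^2$ *dipole data* if $g_n=p$ outside two discs $S_n^\pm$ shrinking to $P_\pm$, the degree on $S_n^\pm$ is $\pm1$, and $\int|J(g_n)|$ is bounded. These maps have degree zero. For $u_n\in\overline{\mathcal C}_{g_n}$, (2.1) gives
$$\int_\Omega\omega(u_n)D(u_n)\cdot\nabla\zeta\longrightarrow\big(\zeta(P_+)-\zeta(P_-)\big)\int_{S^2}\omega. \tag{2.2}$$

We build such data from smooth degree-one maps $\Theta_\varepsilon:\mathbb R^2\to S^2$ with $\Theta_\varepsilon=p$ outside the disc of radius $\varepsilon$ and $\int|\nabla\Theta_\varepsilon|^2\le8\pi+\varepsilon$. They are obtained by truncating and rescaling the inverse stereographic projection.

### Stress and admissible maps

The stress tensor of $u$ is $T(v,w)=|\nabla u|^2\,v\cdot w-2\,\partial_vu\cdot\partial_wu$. Its trace is $|\nabla u|^2$. If $u\in C^\infty(\overline\Omega)$ is harmonic with trace $g$, then $\operatorname{div}T=0$. Hence, for Lipschitz vector fields $Y$,
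$$\int_\Omega T:\nabla Y=\int_{\partial\Omega}T(Y,\nu),\qquad T(Y,\nu)=(Y\cdot\nu)\big(|\nabla g|^2-|\partial_\nu u|^2\big)-2\,\partial_{Y^\top}g\cdot\partial_\nu u. \tag{2.3}$$

Fix $o\in\partial\Omega$ and a small ball $U$ centred at $o$. Suppose $g=p$ on $\partial\Omega\cap U$. We always extend maps by $p$ to $U\setminus\Omega$.

Call $u\in\overline{\mathcal C}_g$ *admissible* if it is weakly harmonic and there is a Radon measure $F\ge0$ on $\partial\Omega\cap U$ such that
$$\int_\Omega T:\nabla Y=-\int Y\cdot\nu\,dF\qquad\text{for all }Y\in C_c^\infty(U,\mathbb R^3). \tag{2.4}$$
Such a map is stationary in $\Omega\cap U$. Wherever it is smooth up to the boundary, $F=|\partial_\nu u|^2\mathcal H^2$.

**Lemma 2.1.** *Harmonic maps in $C^\infty(\overline\Omega)$ with trace $g$ are admissible. So are maps $u\in\overline{\mathcal C}_g$ with $E(u)=m(g)$.*

*Proof.* The first assertion follows from (2.3). In the second case $u$ minimizes $E$ in $\overline{\mathcal C}_g$. This class is preserved by the variations $(u+t\varphi)/|u+t\varphi|$ with $\varphi\in C_c^\infty(\Omega,\mathbb R^3)$, so $u$ is weakly harmonic.

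Let $Y\in C_c^\infty(U,\mathbb R^3)$ satisfy $Y\cdot\nu\le0$. For $t\ge0$ its flow $\phi_t$ maps $\Omega$ into $\Omega$, so $u\circ\phi_t^{-1}\in\overline{\mathcal C}_g$. Differentiating the energy gives $\int T:\nabla Y\ge0$. This functional therefore vanishes when $Y\cdot\nu=0$, and is a positive functional of $-Y\cdot\nu$. The Riesz theorem gives $F$. ∎

**Lemma 2.2.** *Let $u$ be admissible and $z\in\partial\Omega$. The following hold for balls contained in $U$, with constants independent of $u$.*

(a) *The function $e^{CR}R^{-1}E(u,B_R(z))$ is nondecreasing in $R$.*

(b) *$F(B_R(z))\le CR^{-1}E(u,B_{2R}(z))$.*

(c) *If $|u-p|\le\frac12$ on $B_R(q)$, then $u$ is smooth in $\overline\Omega\cap B_R(q)$, and $|\nabla u|\le CR^{-1}\sup_{B_R(q)}|u-p|$ on $B_{R/2}(q)$.*

(d) *For each $\eta>0$ there is $\varepsilon>0$ such that $R^{-1}E(u,B_R(q))+R^{-3}\int_{B_R(q)}|u-p|^2\le\varepsilon$ implies $|u-p|\le\eta$ on $B_{R/2}(q)$.*

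*Proof.* (a) Let $\pi$ be the nearest-point projection to $\partial\Omega$. The field
$$Y(q)=q-z-\big[(\pi q-z)\cdot\nu(\pi q)\big]\nu(\pi q)$$
is tangent to $\partial\Omega$, vanishes at $z$, and has $\nabla Y=I+O(|q-z|)$. Use it in (2.4) with radial cutoffs. This gives $(1-CR)E(u,B_R)\le(R+CR^2)\frac{d}{dR}E(u,B_R)$ for almost every $R$, which implies (a).

(b) Use a cutoff times $-\nu(z)$ in (2.4).

(c) The function $\operatorname{dist}_{S^2}(u,p)$ is subharmonic and has zero trace on $\partial\Omega$. An exterior-ball barrier bounds it on $B_{3R/4}(q)$ by $CR^{-1}\operatorname{dist}(\cdot,\partial\Omega)\sup|u-p|$. Now (R1) gives the gradient bound. Linear elliptic regularity gives smoothness.

(d) Let $q'\in\Omega\cap B_{R/2}(q)$ and $d=\operatorname{dist}(q',\partial\Omega)$. If $d\ge R/8$, apply (R2) on $B_{R/8}(q')$. Otherwise (a) and the Poincaré inequality give
$$d^{-1}E(u,B_{2d}(\pi q'))+d^{-3}\int_{B_{2d}(\pi q')}|u-p|^2\le C\varepsilon,$$
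and we apply (R2) on $B_d(q')$. In both cases $|u(q')-p|\le C\sqrt\varepsilon$. ∎

## 3. The improvement lemma

A *frame* is a pair $(z,e)$, where $z\in\partial\Omega$ and $e$ is a unit tangent vector at $z$. Put $\kappa(z,e)=-e\cdot\partial_e\nu$. The boundary geodesic with these initial data has acceleration $\kappa\nu$ at $z$. We call the frame *concave* if $\kappa>0$.

Fix a concave frame $(o,e_0)$. Let $\mathcal F$ be a small compact neighbourhood of it, on which $z\in U$, $e\cdot e_0\ge\frac12$ and $\kappa\ge\frac12\kappa(o,e_0)$. All constants in this section are uniform over $\mathcal F$.

### Coordinates

For $(z,e)\in\mathcal F$, the osculating circle of the geodesic is
$$c(s)=z+\kappa^{-1}\sin(\kappa s)\,e+\kappa^{-1}(1-\cos\kappa s)\,\nu(z).$$
Put $e_s=c'$ and $e_y=-c''/\kappa$. Choose the constant vector $e_x$ so that $(e_s,e_x,e_y)$ is a positive orthonormal basis. Then $e_s'=-\kappa e_y$ and $e_y'=\kappa e_s$. Use the coordinates
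$$q=c(s)+xe_x+ye_y(s),\qquad \rho=\sqrt{x^2+y^2},\qquad h=1+\kappa y.$$
The volume element is $h\,ds\,dx\,dy$, and $\nabla s=e_s/h$. Write $u_s=\partial_{e_s}u$, $T_{sx}=T(e_s,e_x)$, and so on. Set $Q_r=\{|s|<r,\ \rho<r\}\subset B_{2r}(z)$.

Near $z$ we have $\Omega=\{y>b(s,x)\}$, where $b$ has uniformly bounded derivatives, $\nabla b(0)=0$ and $b(s,0)=O(|s|^3)$. Put $X=xe_x+ye_y$. Since $b-xb_x=b(s,0)+O(x^2)$, on $\partial\Omega\cap Q_r$ we have
$$|y|\le C(r^3+r\rho),\qquad |\nu+e_y|\le Cr,\qquad |X\cdot\nu|\le C(r^3+\rho^2). \tag{3.1}$$

For $\psi=\psi(s)$, define $Y_x=\psi e_x-x\psi'e_s$ and $Y_y=\psi e_y-y\psi'e_s$. Direct differentiation gives
$$h\,T:\nabla X=2|u_s|^2+\kappa y|\nabla u|^2, \tag{3.2}$$
$$h\,T:\nabla Y_y=(\kappa\psi-y\psi'')T_{ss}, \tag{3.3}$$
$$h\,T:\nabla Y_x=-x\psi''T_{ss}+\kappa\psi'(xT_{sy}-yT_{sx}). \tag{3.4}$$
The field $he_s$ generates rotations about the axis of the circle, so $T:\nabla(he_s)=0$.

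### Statement

For a parameter $\sigma\in(0,\frac1{20}]$ and small $r$, put
$$a=1-\sigma,\qquad W=r^{2+\sigma},\qquad A(\rho)=r^{-\sigma}\rho^a+(W/\rho)^a.$$
Note that $r^3\ll W\ll r^2$. Fix $\omega_*\in C^\infty(S^2)$ with integral $1$ that vanishes on $\{|\cdot-p|\le1\}$. By (2.1), the field $D_*(u)=\omega_*(u)D(u)$ is divergence free in $U$ for every admissible $u$.

We say that $u$ is *trapped at* $(z,e,r)$ if

- **(i)** $|u-p|\le A(\rho)$ almost everywhere in $Q_r$;
- **(ii)** $\int_{Q_r}D_*(u)\cdot\nabla\zeta\ge\frac12$, where $\zeta$ is smooth, equal to $0$ near $s=-r$ and equal to $1$ near $s=r$.

For small $r$, (i) gives $|u-p|\le\frac12$, and hence $D_*(u)=0$, on $Q_r\cap\{\rho\ge10W\}$. So the integral in (ii) does not depend on $\zeta$. It equals the flux of $D_*(u)$ through almost every slice $\{s=\text{const}\}$.

**Lemma 3.1.** *There are $\sigma\in(0,\frac1{20}]$, $\theta\in(0,\frac1{10}]$ and $\tau,r_*>0$ with the following property. Let $u$ be admissible and trapped at $(z,e,r)$, where $(z,e)\in\mathcal F$ and $r\le r_*$. Suppose*
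$$E(u,B_R(z))\le(16\pi+\tau)R\qquad\text{for }0<R\le4r. \tag{3.5}$$
*Then for every $d\in[-W,W]$ there is a frame $(\tilde z,\tilde e)$ such that $u$ is trapped at $(\tilde z,\tilde e,\theta r)$ and*
$$(\tilde z-z)\cdot e_0=d,\qquad|\tilde z-z|+|\tilde e-e|\le r.$$

*Proof.* In Steps 1–4 we assume only that $\tau\le1$ and that $r$ is small. We choose $\sigma$ in Step 2 and $\theta$ in Step 3. Let $\chi$ be a smooth cutoff with $0\le\chi\le1$, equal to $1$ on $[0,\frac14]$ and supported in $[0,\frac12)$.

**Step 1: the boundary force is small.** Lemma 2.2(c), on balls of radius $\rho/10$, gives
$$|\nabla u|\le CA(\rho)/\rho\qquad\text{for }|s|\le\tfrac78r,\quad 20W\le\rho\le\tfrac r2. \tag{3.6}$$
Using (3.5) on $\{\rho\le20W\}$, we obtain
$$\int_{|s|\le7r/8,\ \rho\le r/2}\rho|\nabla u|^2\le CWr+Cr\int_{20W}^rA(\rho)^2\,d\rho\le CWr. \tag{3.7}$$

Take $\psi\ge0$ supported in $|s|<\frac78r$ and equal to $1$ on $|s|\le\frac34r$, with $|\psi^{(j)}|\le Cr^{-j}$. Test (2.4) with $\chi(\rho/r)Y_y$. By (3.3) and (3.7), the term without derivatives of $\chi$ is $O(r+W/r)=O(r)$. By (3.6), the other term is $O(A(r)^2)=O(r^{2-4\sigma})$.

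On the boundary, $-Y_y\cdot\nu\ge\psi/2-Cr$. Also $F(Q_r)\le C$ by Lemma 2.2(b). Hence
$$F\big(\{|s|\le\tfrac34r,\ \rho\le\tfrac r4\}\big)\le Cr. \tag{3.8}$$

**Step 2: propagation of smallness.** We claim that, for some $\beta>0$ independent of $\sigma$,
$$|u-p|\le Cr^\beta\qquad\text{on }\{\rho=30W,\ |s|\le\tfrac58r\}. \tag{3.9}$$

Fix one of these circles and dilate space by $1/W$. Let $v$ be the dilated component $u_1$ or $u_2$, which is zero outside the dilated domain. In the unit neighbourhood of the circle, (3.6) gives $|v|+|\nabla v|\le C$ and
$$\Delta v+Vv=-(\partial_\nu v)\,\mathcal H^2|_{\Sigma},\qquad |V|\le C,$$
where $\Sigma$ is the dilated boundary. The integral $\int_\Sigma|\partial_\nu v|^2$ is invariant under dilation, and $\Sigma$ is a graph of bounded slope. So (3.8) and the trace inequality bound the right side in $H^{-1}$ by $Cr^{1/2}$. None of these constants depends on $\sigma$.

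Fix $R\le\frac14$ so small that $-\Delta-V$ is uniformly coercive on $H_0^1(B_{4R})$. On a ball $B_{4R}$ centred on the circle, $v$ is the sum of a solution of the homogeneous equation and a function of $H_0^1$ norm at most $Cr^{1/2}$. By (R3),
$$\|v\|_{L^2(B_{2R})}\le C\big(\|v\|_{L^2(B_R)}+r^{1/2}\big)^\alpha.$$

Start at the point with original coordinates $(x,y)=(0,-30W)$. There $v=0$ on $B_R$, by (3.1). Go around the circle in a bounded number of steps of length at most $R$. This bounds the $L^2$ norm of $v$ near the circle by $Cr^{\beta'}$ for a fixed $\beta'>0$. Interpolation with the Lipschitz bound proves (3.9).

**From now on, fix $\sigma=\min\{\frac1{20},\frac\beta5\}$.**

**Step 3: a barrier.** Write $(x,y)=\rho(\sin\vartheta,\cos\vartheta)$. By (3.1), $|\vartheta|\le\frac\pi2+o(1)$ on $\Omega\cap Q_r\cap\{\rho\ge W\}$ as $r\to0$. Put
$$\phi_\pm=\rho^{\pm a}\cos\big((1-\tfrac\sigma2)\vartheta\big).$$
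We have $\Delta=\partial_x^2+\partial_y^2+\kappa h^{-1}\partial_y+h^{-2}\partial_s^2$ and $a<1-\frac\sigma2<1$. So on this set, for small $r$ and some $c_0>0$,
$$c_0\rho^{\pm a}\le\phi_\pm\le\rho^{\pm a},\qquad\Delta\phi_\pm\le-c_0\rho^{\pm a-2}.$$

Choose $\eta(s)\in[0,1]$ with $\eta=0$ for $|s|\le\frac r2$, $\eta(\pm\frac58r)=1$ and $|\eta''|\le Cr^{-2}$. Let
$$\Phi=r^{-\sigma}\phi_++(r^{5\sigma}+\eta)W^a\phi_-.$$
Then
$$\Delta\Phi\le-c_0\rho^{a-2}+Cr^{-2}W^a\rho^{-a}\le0,$$
because $r^{-2}W^a\rho^{2-2a}\le(W/r^2)^a\to0$.

On the boundary of $\Omega\cap\{|s|<\frac58r,\ 30W<\rho<r\}$ we have $\operatorname{dist}_{S^2}(u,p)\le C\Phi$. This is trivial on $\partial\Omega$. It follows from (3.9) on $\rho=30W$, and from (i) on the remaining parts. The maximum principle gives
$$|u-p|\le C_1A_1(\rho),\qquad A_1(\rho):=r^{-\sigma}\rho^a+r^{5\sigma}(W/\rho)^a, \tag{3.10}$$
for $|s|\le\frac r2$ and $30W\le\rho<r$.

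**Fix $\theta\le\frac1{10}$ with $\theta^{-\sigma}\ge2C_1$.**

By Lemma 2.2(c),
$$|\nabla u|\le CA_1(\rho)/\rho\qquad\text{for }|s|\le\tfrac25r,\quad 40W\le\rho\le\tfrac r2. \tag{3.11}$$
In particular,
$$\int_{|s|\le2r/5,\ 40W\le\rho\le r/2}\rho|\nabla u|^2\le Cr\big(r^{3-4\sigma}+r^{10\sigma}W\big)=o(Wr). \tag{3.12}$$

**Step 4: the use of concavity.** Put $\rho_0=r^{1+4\sigma}$. Then
$$A_1(\rho_0)=r^{1+2\sigma-4\sigma^2}+r^{1+\sigma+3\sigma^2}\le2W/r.$$
So (3.5) and (3.11) give, with both integrals restricted to $|s|\le\frac25r$,
$$\int_{\rho\le\rho_0}\rho^2|\nabla u|^2\le CW^2r,\qquad\int_{\rho_0/4\le\rho\le\rho_0}|\nabla u|^2\le\frac{CW^2}r. \tag{3.13}$$

Take $\psi$ supported in $|s|<\frac25r$ and equal to $1$ on $|s|\le\frac r3$, with $|\psi'|\le C/r$. Write $\chi_0=\chi(\rho/\rho_0)$ and test (2.4) with $\psi^2\chi_0X$. By (3.2), the main term is
$$\int\psi^2\chi_0h^{-1}\big(2|u_s|^2+\kappa y|\nabla u|^2\big).$$
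We estimate the other terms, and the negative part of this one.

- Since $|T(X,e_s)|\le2\rho|\nabla u||u_s|$, the term containing $\psi'$ is at most $\int\psi^2\chi_0h^{-1}|u_s|^2+CW^2/r$ in absolute value, by (3.13).
- The term containing $\nabla\chi_0$ is $O(W^2/r)$, by (3.13).
- The boundary term is $O((r^3+\rho_0^2)r)=O(W^2/r)$, by (3.1) and (3.8).
- In $\Omega$ we have $y\ge-C(r^3+r\rho)$. By (3.7), the negative part of $y$ contributes $O(r^4)=O(W^2/r)$.

Since $\kappa$ has a positive lower bound, we conclude that
$$\int_{|s|\le r/3,\ \rho\le100W}\big(|u_s|^2+|y||\nabla u|^2\big)\le\frac{CW^2}r. \tag{3.14}$$

**Step 5: the rescaled energy converges to a line.** Suppose that no $\tau,r_*$ work for our $\sigma$ and $\theta$. Then there is a sequence of counterexamples with $r\to0$ and $\tau\to0$. We omit its index and pass freely to subsequences.

Put $t=s/r$, $\xi=(x,y)/W$ and $Z=\{|t|<\frac13,\ |\xi|<100\}$. Let $\lambda^r$ be the measure $r^{-1}|\nabla u|^2dq$, written in these variables and restricted to $Z$. We may assume $\lambda^r\rightharpoonup\lambda$. By (3.5), (3.12), (3.14) and $W=o(r^2)$,
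$$\lambda(Z)\le\frac{16\pi}3,\qquad\operatorname{spt}\lambda\subset\{|\xi_1|\le40,\ \xi_2=0\}. \tag{3.15}$$

Let $\varphi(t,\xi)$ be smooth on $\overline Z$ and zero near $|\xi|=100$. Set
$$M_\varphi(t)=\int_{s=rt}\varphi\,T_{ss}\,h\,dx\,dy.$$
Test (2.4) with $\psi(s)\varphi\,he_s$, for arbitrary $\psi\in C_c^\infty(-\frac r3,\frac r3)$. Use $|T_{sx}|+|T_{sy}|\le C|u_s||\nabla u|$ and (3.14) in the interior, and (3.1) and (3.8) on the boundary. This bounds the essential variation of $M_\varphi$:
$$\operatorname{Var}M_\varphi\le C_\varphi\big(\lambda^r(\operatorname{spt}\varphi)+\lambda^r(\operatorname{spt}\varphi)^{1/2}+r^2\big). \tag{3.16}$$

Let $w_t(\xi)=u(rt,W\xi)$ be the slice maps. Apply BV compactness to $M_\varphi$ for a countable dense family of functions $\varphi(\xi)$, including cutoffs that exhaust the disc. By (3.14), the slice integrals of $|u_s|^2$ tend to zero in $L^1(dt)$. Hence, along one subsequence,
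$$|\nabla w_t|^2d\xi\rightharpoonup\lambda_t\quad\text{for almost every }t,\qquad\lambda=dt\otimes\lambda_t.$$

Fix a typical $t$. By (3.15), and since $w_t=p$ on $\{\xi_2<-1\}$, we have $w_t\rightharpoonup p$ in $H^1(\{|\xi|<90\})$. By (3.10) and (3.11), the convergence is in Lipschitz norm near $|\xi|=50$. The area form of $S^2$ multiplied by $1-4\pi\omega_*$ is exact. So Stokes' theorem and (ii) give
$$\int_{|\xi|<50}J(w_t)=4\pi\int_{|\xi|<50}\omega_*(w_t)J(w_t)+o(1)\ge2\pi+o(1).$$
By (R4) and $|\nabla w_t|^2\ge2|J(w_t)|$, the measure $\lambda_t$ has an atom of mass at least $8\pi$. These atoms use up all the mass allowed by (3.15). Therefore
$$\lambda_t=8\pi\delta_{(\ell(t),0)},\qquad|\ell(t)|\le40.$$

We show that $\ell$ is affine. For $\psi_0\in C_c^\infty(-\frac13,\frac13)$, test (2.4) with $\chi(2\rho/r)Y_x$, where $\psi(s)=\psi_0(s/r)$. The last term of (3.4) contributes $O(W)$, by (3.7). The derivative of the cutoff contributes $O(r^{2-4\sigma})$. The boundary contributes $O(r^2)$, by (3.1) and (3.8). All three are $o(W/r)$. Thus
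$$\frac1{Wr}\int\chi(2\rho/r)\,h^{-1}x\,\psi_0''(s/r)\,T_{ss}\longrightarrow0.$$
By (3.12) and (3.14), this says that $\int\ell\,\psi_0''\,dt=0$. So $\ell$ is affine.

**Step 6: uniform convergence off the line.** We claim that, for each $\varepsilon>0$,
$$u\to p\quad\text{uniformly on }\{|t|\le\tfrac14,\ |\xi|\le90,\ |\xi-(\ell(t),0)|\ge\varepsilon\}. \tag{3.17}$$

Let $\varphi\in C_c^\infty(Z)$ be nonnegative, with support disjoint from $\operatorname{spt}\lambda$. Then $M_\varphi$ vanishes near $t=\pm\frac13$, so (3.16) gives $\|M_\varphi\|_\infty\to0$. Recall that $|\nabla u|^2=T_{ss}+2|u_s|^2$. On every $s$-interval $I$ of length $O(W)$, (3.14) therefore gives
$$\int_{s\in I}\varphi|\nabla u|^2=o(W)+O(W^2/r)=o(W).$$

Take any sequence of points in the set (3.17), with coordinates $s$ satisfying $s/r\to t_*$. Dilate by $1/W$ about $c(s)$. The dilated maps have energy tending to zero on compact subsets of
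$$\mathbb R\times\big(\{|\xi|<100\}\setminus\{(\ell(t_*),0)\}\big).$$
This set is connected, and the maps equal $p$ on a fixed open part of it. So they converge to $p$ in $H^1_{\rm loc}$ there. Lemma 2.2(d) proves (3.17).

**Step 7: the new frame.** Let $\alpha(s)\in\partial\Omega$ have coordinates $s$, $x=W\ell(s/r)$ and $y=b(s,x)$. We have $\alpha(0)=z+O(W)$, $\alpha'=e+O(r)$ and $e\cdot e_0\ge\frac12$. So there is $s_0=O(W)$ with $(\alpha(s_0)-z)\cdot e_0=d$.

Put $\tilde z=\alpha(s_0)$ and $\tilde e=\alpha'(s_0)/|\alpha'(s_0)|$. Then
$$\tilde z=z+s_0e+W\ell(0)e_x+O(r^3),\qquad\tilde e=e+\frac Wr\ell'e_x+O(W),$$
and $\kappa(\tilde z,\tilde e)\nu(\tilde z)=\kappa\nu(z)+O(r)$. In particular, $|\tilde z-z|+|\tilde e-e|=o(r)$. Taylor expansion of the two circles gives
$$\tilde c(s-s_0)=c(s)+W\ell(s/r)e_x+O(r^3)\qquad\text{for }|s|\le r/3.$$
The new tube $\tilde Q_{\theta r}$ lies in $Q_{r/4}$. Since $r^3=o(W)$, the distance $\tilde\rho$ to the new circle satisfies, on $\tilde Q_{\theta r}$,
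$$|\tilde\rho-\rho|\le41W,\qquad\tilde\rho\le W|\xi-(\ell(t),0)|+o(W). \tag{3.18}$$

Put $\tilde W=\theta^{2+\sigma}W$. The new condition (i) reads $|u-p|\le(\theta r)^{-\sigma}\tilde\rho^a+(\tilde W/\tilde\rho)^a$. We check it for small $r$ in three regions.

- If $\tilde\rho\le\tilde W/4$, the right side is at least $2$.
- If $\tilde\rho\ge\tilde W/4$ and $\rho\le90W$, the left side is $o(1)$ by (3.17) and (3.18). The right side is at least $(\theta^{2+\sigma}/131)^a$.
- If $\rho\ge90W$, then $\rho/2\le\tilde\rho\le2\rho$, so (3.10) gives $|u-p|\le2C_1A_1(\tilde\rho)$. This suffices, since $2C_1\le\theta^{-\sigma}$ and $r^{5\sigma}\to0$.

For (ii), choose $\zeta=\zeta(s)$ with $\zeta'$ supported in $|s|\le\theta r/2$. This function is allowed for both tubes. Within $Q_r$, the integrand $D_*(u)\cdot\nabla\zeta$ is supported in $\{|s|\le\theta r/2,\ \rho\le10W\}\subset\tilde Q_{\theta r}$. So the two fluxes agree.

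Thus the conclusion of the lemma holds far along our sequence of counterexamples, a contradiction. ∎

## 4. No concentration along a concave geodesic

**Proposition 4.1.** *Let $\gamma\subset\overline\Omega$ be a smooth embedded arc of length $|\gamma|$ from $P_-\in\partial\Omega$ to $P_+\in\partial\Omega$. Suppose that near an interior point $o$ of the arc, $\gamma$ is a geodesic of $\partial\Omega$ whose tangent frame $(o,e_0)$ is concave. Let $g_n$ be dipole data for $P_\pm$. Then there are no maps $u_n\in\overline{\mathcal C}_{g_n}$, admissible in a fixed small ball $U$ about $o$, such that*
$$\limsup E(u_n)\le8\pi|\gamma|,\qquad E(u_n,\Omega\setminus N)\to0\ \text{ for every neighbourhood }N\text{ of }\gamma. \tag{4.1}$$

*Proof.* Suppose such maps exist. Pass to weak limits $\mu$ of $|\nabla u_n|^2dq$ and $\mathbf D$ of $D(u_n)\,dq$. Both are supported on $\gamma$, and $2|\mathbf D|\le\mu$.

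Every smooth function on $\gamma$ has an extension $\zeta$ whose gradient along $\gamma$ is tangent to $\gamma$. So (2.2), with $\omega=1$, gives $\gamma'\cdot\mathbf D=4\pi\mathcal H^1|_\gamma$. With (4.1), this forces
$$\mu=8\pi\mathcal H^1|_\gamma.$$
Moreover, $U\setminus\gamma$ is connected and $u_n=p$ on $U\setminus\Omega$. Hence $u_n\to p$ in $H^1_{\rm loc}(U\setminus\gamma)$. By Lemma 2.2(d), the convergence is locally uniform.

Take the constants of Lemma 3.1. For small $R_0$, Lemma 2.2(a) gives
$$R^{-1}E(u_n,B_R(z))\le e^{CR_0}R_0^{-1}E(u_n,B_{R_0+R_0^2}(o))$$
whenever $R\le R_0$ and $z\in\partial\Omega\cap B_{R_0^2}(o)$. The right side converges to $16\pi+O(R_0)$. Fix $R_0$ so that this limit is less than $16\pi+\tau$.

Next fix $r_0\le\min\{r_*,R_0^2/4\}$ and put $W_0=r_0^{2+\sigma}$. Choose $r_0$ so small that all frames within $2r_0$ of $(o,e_0)$ lie in $\mathcal F$, and that $\gamma\cap Q_{2r_0}$ is a single subarc contained in $\{\rho<W_0/8\}$. This is possible because $\gamma$ stays within $O(r_0^3)$ of its osculating circle.

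For large $n$, the map $u_n$ is trapped at $(o,e_0,r_0)$. Condition (i) is trivial for $\rho\le W_0/4$ and follows from uniform convergence elsewhere. For (ii), extend $\zeta$ smoothly so that it is locally constant near $\gamma\setminus Q_{r_0}$. By (2.2) and (4.1), the flux tends to $1$.

Fix one such $u=u_n$, with $n$ large enough that the energy ratios above are at most $16\pi+\tau$. Let $d\in[-W_0,W_0]$. Apply Lemma 3.1 once with this $d$, and then repeatedly with offset $0$. We obtain frames $(z_j,e_j)$ at which $u$ is trapped with radius $r_j=\theta^jr_0$. The total displacement is at most $\sum r_j<2r_0$, so the hypotheses of the lemma hold at every step.

The points $z_j$ converge to a point $z(d)$ with $(z(d)-o)\cdot e_0=d$ and $|z(d)-z_j|\le2r_j$. Condition (ii), with $|\nabla\zeta|\le C/r_j$, gives
$$E\big(u,B_{4r_j}(z(d))\big)\ge r_j/C\qquad\text{for all }j.$$
So the set
$$\Big\{q:\limsup_{R\to0}R^{-1}E(u,B_R(q))>0\Big\}$$
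has an orthogonal projection containing an interval. But this set is $\mathcal H^1$-null, because $|\nabla u|^2\in L^1$ [EG, §2.4.3]. This is a contradiction. ∎

## 5. Proof of Theorem 2

A domain whose principal curvatures are everywhere nonnegative is convex. So $\Omega$ has a concave frame $(o,e_0)$. Let $\gamma(s)$ be the corresponding boundary geodesic.

**A calibration.** In this section, $(s,x)$ are Fermi coordinates on $\partial\Omega$ along $\gamma$, and $y\ge0$ is the distance to $\partial\Omega$. With $\kappa(s)=\kappa(\gamma(s),\gamma'(s))$,
$$|\nabla s|^2=1-2\kappa(s)y+O(x^2+y^2),\qquad\nabla s\cdot\nabla x=O(y),\qquad|\nabla x|^2=1+O(y).$$
Put $\zeta_0=s(1-Mx^2)$. Choose first $M$ large and then a small neighbourhood $V$ of $o$. For some $c_0>0$ we then have
$$|\nabla\zeta_0|^2\le1-c_0(y+x^2)\qquad\text{on }V\cap\overline\Omega.$$

Take $\eta\in C_c^\infty(V)$ with $0\le\eta\le1$ and $\eta=1$ near $o$. For small $l>0$, set
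$$\zeta=\eta\,\max\{-l,\min\{l,\zeta_0\}\},\qquad P_\pm=\gamma(\pm l),$$
and restrict $\gamma$ to $[-l,l]$. On $\overline\Omega\cap\operatorname{spt}\nabla\eta\cap\{|\zeta_0|\le l\}$, the quantity $y+x^2$ has a positive lower bound independent of small $l$. Differentiating $\eta$ contributes only $O(l)$ to $\nabla\zeta$. We can therefore fix $l$ so that
$$\zeta(P_\pm)=\pm l,\qquad|\nabla\zeta|\le1\text{ in }\Omega,\qquad\|\nabla\zeta\|_{L^\infty(\Omega\setminus N)}<1 \tag{5.1}$$
for every neighbourhood $N$ of $\gamma$.

**Dipole insertion.** The curves
$$\gamma_n(s)=\gamma(s)-n^{-1}(l^2-s^2)\,\nu(\gamma(s))$$
lie in $\Omega$ for $|s|<l$ and meet $\partial\Omega$ transversally at $P_\pm$. Their lengths tend to $2l$. Prolong them slightly beyond $P_\pm$.

In a thin tube about $\gamma_n$, use positively oriented orthonormal normal coordinates $\xi$, and define $v_n=\Theta_{\varepsilon_n}(\xi)$. Put $v_n=p$ elsewhere in $\overline\Omega$. If $\varepsilon_n\to0$ fast enough, then $v_n$ is smooth, $E(v_n)\to8\pi|\gamma|$, and the traces $g_n$ are dipole data. Hence
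$$\limsup m(g_n)\le8\pi|\gamma|.$$

**Conclusion.** Suppose that for infinitely many $n$ there is $u_n\in\overline{\mathcal C}_{g_n}$ with $E(u_n)=m(g_n)$. These maps are admissible near $o$, by Lemma 2.1. By (2.2),
$$\int_\Omega|\nabla u_n|^2|\nabla\zeta|\ge2\int_\Omega D(u_n)\cdot\nabla\zeta\longrightarrow8\pi|\gamma|.$$
Thus $\int(1-|\nabla\zeta|)|\nabla u_n|^2\to0$. By (5.1), the maps satisfy (4.1), contrary to Proposition 4.1. So for $g=g_n$ with $n$ large, $E>m(g)$ on $\overline{\mathcal C}_g$.

Now let $u$ minimize $\mathcal R_g$. If $L(u)=0$, then $E(u)=\mathcal R_g(u)=m(g)$. There are then $u_j\in\mathcal C_g$ with $u_j\rightharpoonup u$ and $E(u_j)\to E(u)$. This convergence is strong, so $u\in\overline{\mathcal C}_g$, which is impossible. Hence $L(u)>0$. Since $\mathcal R_g=E$ on $\mathcal C_g$, the map $u$ is not continuous on $\overline\Omega$. ∎

## 6. Proof of Theorem 1

Here we must prove (4.1) for arbitrary solutions, with no minimality assumption.

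First, a solution $u\in C^2(\Omega)\cap C^0(\overline\Omega)$ of (1.1) is smooth on $\overline\Omega$. Near $z\in\partial\Omega$, the function $\operatorname{dist}_{S^2}(u,g(z))$ is subharmonic with Lipschitz boundary values. It is therefore at most $C_\alpha|q-z|^\alpha$ for every $\alpha<1$, uniformly in $z$. By (R1), $|\nabla u|\le C_\alpha\operatorname{dist}(\cdot,\partial\Omega)^{\alpha-1}$. Thus $\Delta u$ lies in $L^j$ for every finite $j$, and linear regularity applies.

### The domain

After a similarity, $K\subset\{x_3>0\}$, and $\partial K$ contains the disc of radius $3$ about $0$ in $\{x_3=0\}$. Choose smooth even functions $k$ and $f$ on $\mathbb R$ such that

- $k>0$ on $(-1,1)$ and $k=0$ elsewhere;
- $f=0$ on $[-1,1]$, $f>0$ for $1<|s|<2$, and $f(s)=2-|s|$ for $|s|\ge\frac32$.

Put $\kappa(s)=\delta k(s)$. Define a plane curve $\Gamma$ and an orthonormal basis along it by
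$$\Gamma'=e_s,\qquad e_s'=-\kappa e_y,\qquad e_y'=\kappa e_s,\qquad e_x'=0.$$
At $s=0$, take $\Gamma=0$ and let $(e_s,e_x,e_y)$ be the standard basis. Set
$$\Psi_\delta(x_1,x_2,x_3)=\Gamma(x_1)+x_2e_x+\big(x_3-\delta f(x_1)\big)e_y(x_1).$$
Then $\Psi_\delta\to\mathrm{id}$ smoothly on bounded sets. Fix a small $\delta>0$. The domain $\Omega=\Psi_\delta(K)$ is strictly star-shaped: $(q-q_0)\cdot\nu>0$ on $\partial\Omega$ for some $q_0\in\Omega$.

Use coordinates $q=\Gamma(s)+xe_x+ye_y(s)$ on $\overline\Omega$, with $\rho$, $h$ and $u_s$ as in Section 3. Since $f=0$ on the support of $k$, we have
$$\kappa y\ge0\quad\text{on }\overline\Omega.$$

Let $\gamma=\Gamma([-2,2])$ and $P_\pm=\Gamma(\pm2)$. For $|s|<1$, this arc is a boundary geodesic with concave tangent frames. For $1<|s|<2$, it lies in $\Omega$. Near $P_\pm$ the boundary is flat, and $\pm e_s\cdot\nu>0$.

Put $\bar s=\max\{-2,\min\{2,s\}\}$, and define the Lipschitz fields
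$$X=q-\Gamma(\bar s),\qquad Y=\bar s\,e_s.$$
We claim that on $\partial\Omega$,
$$X\cdot\nu\ge0,\qquad\text{and}\qquad Y\cdot\nu\ge0\ \text{ wherever }X\cdot\nu=0. \tag{6.1}$$

The map $\Psi_\delta$ is affine on each plane $\{x_1=\text{const}\}$ and on each half-space $\{\pm x_1\ge\frac32\}$. So at $q=\Psi_\delta(\mathbf x)$ we have
$$X=D\Psi_\delta(\mathbf x)(\mathbf x-\mathbf x_*),\qquad\mathbf x_*=(\bar s,0,\delta f(\bar s))\in\overline K.$$
Convexity of $K$ gives $X\cdot\nu\ge0$. Equality requires the supporting plane at $\mathbf x$ to contain $\mathbf x_*$. This is impossible for $1<|s|<2$, where $\mathbf x_*\in K$. In the other cases $\mathbf x_*$ lies in the flat disc, so that plane is $\{x_3=0\}$. Then $\nu$ is a positive multiple of $-\nabla(y+\delta f(s))$, and $Y\cdot\nu$ is a positive multiple of $-\bar sf'(s)\ge0$. This proves (6.1).

### The data

For large $n$, define $g_n=\Theta_{1/n}(x,y)$ on $\partial\Omega\cap\{|s|>\frac32\}$, and $g_n=p$ elsewhere. These are smooth dipole data. The sets $S_n^\pm$ are flat ellipses of diameter $O(1/n)$ about $P_\pm$, and $\int_{\partial\Omega}|\nabla g_n|^2\le C$. Write $S_n=S_n^+\cup S_n^-$.

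Suppose that infinitely many $g_n$ have harmonic extensions $u_n\in C^\infty(\overline\Omega)$. We verify (4.1) using three vector fields in (2.3).

**The field $q-q_0$.** Strict star-shapedness and Young's inequality give
$$E(u_n)+\int_{\partial\Omega}|\partial_\nu u_n|^2\le C. \tag{6.2}$$

**The field $X$.** For $|s|<2$, formula (3.2) holds, since its derivation does not require $\kappa$ to be constant. For $|s|>2$, we have $T:\nabla X=|\nabla u_n|^2$. Since $|X|=O(1/n)$ on $S_n$, (6.2) gives
$$\int_\Omega T:\nabla X+\int_{\partial\Omega\setminus S_n}(X\cdot\nu)|\partial_\nu u_n|^2=O(1/n).$$
All terms on the left are nonnegative. Therefore
$$\int_\Omega\big(|(u_n)_s|^2+\kappa y|\nabla u_n|^2\big)+E(u_n,\{|s|>2\})+\int_{\partial\Omega\setminus S_n}(X\cdot\nu)|\partial_\nu u_n|^2\longrightarrow0. \tag{6.3}$$

**The field $Y$.** We have $T:\nabla Y=\mathbf 1_{\{|s|<2\}}h^{-1}(T_{ss}-\kappa sT_{sy})$. By (6.2) and (6.3),
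$$E(u_n)=\int_{\partial\Omega}T(Y,\nu)+o(1). \tag{6.4}$$
By (6.1) and compactness, for each $\varepsilon>0$ we have $-Y\cdot\nu\le\varepsilon+C_\varepsilon X\cdot\nu$ on $\partial\Omega$. So (6.2) and (6.3) show that $\partial\Omega\setminus S_n$ contributes at most $o(1)$ to (6.4).

On $S_n^\pm$ we have $Y=2\mathbf e+O(1/n)$, where $\mathbf e=\pm e_s$ and $\mathbf e\cdot\nu>0$. Regard $w=\Theta_{1/n}(x,y)$ as a function of three variables, so that $\partial_{\mathbf e}w=0$. Since $u_n=w$ on $S_n^\pm$, we can write $\nabla u_n=\nabla w+\mathbf v\otimes\nu$ there. Expanding gives
$$T(\mathbf e,\nu)=(\mathbf e\cdot\nu)\big(|\nabla w|^2-|\mathbf v|^2\big)\le(\mathbf e\cdot\nu)|\nabla w|^2.$$
Projection along $\mathbf e$ now yields
$$\int_{S_n^\pm}T(\mathbf e,\nu)\le\int_{\mathbb R^2}|\nabla\Theta_{1/n}|^2\le8\pi+\frac1n.$$
Hence (6.4) gives
$$\limsup E(u_n)\le32\pi=8\pi|\gamma|. \tag{6.5}$$

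**Concentration.** Apply (2.2) with $\omega=1$ and $\zeta=\bar s\,\chi(\rho/\varepsilon)$. The gradient of $\chi(\rho/\varepsilon)$ is orthogonal to $e_s$. The components of $D(u_n)$ orthogonal to $e_s$ are bounded by $C|(u_n)_s||\nabla u_n|$, which tends to zero in $L^1$. Consequently
$$\int_{\Omega\cap\{|s|<2\}}\chi(\rho/\varepsilon)\,h^{-1}D(u_n)\cdot e_s\longrightarrow16\pi.$$
Since $h\ge1$, it follows that
$$\liminf E\big(u_n,\{|s|<2,\ \rho<\varepsilon\}\big)\ge32\pi\qquad\text{for every }\varepsilon>0.$$
Together with (6.5), this is (4.1). By Lemma 2.1 the maps are admissible near $o=\Gamma(0)$, so Proposition 4.1 gives a contradiction. Thus, for all large $n$, the data $g_n$ have no continuous harmonic extension.

### Approximation of a convex domain

Every convex domain has a boundary point with positive principal curvatures, for example a point farthest from a given interior point. Near it, the domain lies above the graph of a smooth convex function $\psi$, with $\psi(x')$ comparable to $|x'|^2$.

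Choose a smooth convex nondecreasing function $G$ that is constant on $(-\infty,1]$ and satisfies $G(t)=t$ for $t\ge3$. Replace $\psi$ by $\varepsilon^2G(\psi/\varepsilon^2)$. The new domain is smooth and convex, and its boundary contains a flat disc.

The change is supported in $|x'|\le C\varepsilon$ and has uniformly bounded second derivatives. It therefore tends to zero in $C^{1,\alpha}$ for every $\alpha<1$. Applying the construction above to these domains, with $\delta$ sufficiently small, completes the proof. ∎
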